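\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{thm}{Theorem}[subsection]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\Area}{\operatorname{Area}}

\begin{document}
\title{\bf\large The filling area of random walk loops\\ and the averaged Dehn function}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $W_n$ be a uniformly chosen closed path of length $n$ in $\Z^d$ ($d\ge2$), and let $\Area(W_n)$ be the least number of unit squares across which it must be pushed in order to contract it. We prove that
\[
\frac{\Area(W_n)}{n\log n}\longrightarrow\kappa_d\in(0,\infty)\quad\text{in }L^1 .
\]
This determines the asymptotics of Gromov's averaged Dehn function of $\Z^d$. We also show that Young's upper bounds for averaged Dehn functions are sharp for every nilpotent group whose Dehn function has order $n^\alpha$, $\alpha\ge2$.
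\end{abstract}

\section{Introduction and Main Results}
\subsection{Introduction}

Consider a simple random walk in $\Z^d$ ($d\ge2$) conditioned to be back at the origin at an even time $n$. Its steps spell a word $W_n$, which is uniform among the words of length $n$ that are trivial in
\begin{equation}\label{pres}
\Z^d=\langle a_1,\dots,a_d\mid [a_i,a_j],\ i<j\rangle .
\end{equation}
The area of a trivial word is the least number of relations needed to reduce it to the empty word. The largest area at length $n$ is the Dehn function, which has order $n^2$ for $\Z^d$. Gromov \cite{Gr} proposed to study the mean area $\overline\delta(n)$ instead, and expected it to be of smaller order in many groups. Kukina and Roman'kov \cite{KR} confirmed this for $\Z^d$, and Bogopolski and Ventura \cite{BV} obtained the bound $O(n(\log n)^2)$. Young \cite{Y} proved that a nilpotent group with Dehn function $O(n^\alpha)$ satisfies
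\begin{equation}\label{young}
\overline\delta(n)=O(n\log n)\ \text{ if }\alpha=2,\qquad \overline\delta(n)=O(n^{\alpha/2})\ \text{ if }\alpha>2 .
\end{equation}
He also showed that the second bound is sharp in cases which include the non-abelian free nilpotent groups. This leaves the following problems.
\begin{itemize}
\item[(i)] Is $n\log n$ the true order of $\overline\delta(n)$ for $\Z^d$, and in particular for $\Z^2$?
\item[(ii)] Is there an asymptotic formula, and does a typical loop obey it?
\item[(iii)] Is \eqref{young} sharp for every nilpotent group with Dehn function of order $n^\alpha$?
\end{itemize}
To our knowledge these have remained open. We answer all three in the affirmative.

The plane is the delicate case of (i). The natural lower bound there is the sum over all unit squares of the absolute winding number of the loop. Werner \cite{W} showed that the set around which a Brownian path winds $k$ times has area of order $k^{-2}$. Cutting this off at $k\approx\log n$ suggests that winding numbers give only $n\log\log n$. (We recall a lower bound of this order being attributed to Schramm; we do not use it.) So the proof has to detect area which is invisible in homology.

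For (ii) we take the idea of Shiraishi \cite{S}, who upgraded the up-to-constants estimate for the non-intersection probability of two random walks to an exact asymptotic formula. In his problem, as in ours, the limit exists for Brownian motion because of scaling, which the walk lacks. He couples the walk with Brownian motion, uses the coupling only above a mesoscopic scale at which its error is harmless, and controls the smaller scales separately. We carry this out for the area. The Skorohod embedding used in \cite{S} has a polynomial error and would cost us a positive fraction of the scales. We therefore use the Koml\'os--Major--Tusn\'ady coupling, which costs only $O(\log\log n)$ of them.

It remains to see that the Brownian constant is not zero, and this needs a new argument. A filling of a planar loop gives two systems of non-crossing chords, and the area is at least the number of crossings between the two. We assign a scale to every crossing. If some scale $R$ carries few crossings, then the word recording how the walk traverses a grid of mesh $R$ cancels almost completely in the free group. This is exponentially unlikely by Kesten's theorem. Hence each of order $\log n$ scales carries at least $cn$ crossings on average. The last step is related to the known fact that a non-crossing matching of a random word in a free group misses a positive fraction of the letters (see \cite{GK}).

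The letters $c,C$ stand for positive finite constants whose values may vary. They may depend on the dimension, the presentation and the step distribution. Any other dependence is shown by a subscript.

\subsection{Framework and Main results}

Let $G=\langle\mathcal X\mid\mathcal R\rangle$ be a finite presentation. Words are taken in the alphabet $\mathcal X^{\pm1}$ and need not be reduced. If $w$ is trivial in $G$, let $\Area(w)$ be the least $N$ such that
\begin{equation}\label{areadef}
w=\prod_{i=1}^N u_ir_i^{\pm1}u_i^{-1},\qquad r_i\in\mathcal R,
\end{equation}
holds in the free group. Let $\delta(n)$ be the largest area of a trivial word of length at most $n$. For even $n$, let $W_n$ be a uniformly chosen trivial word of length $n$ and put
\[
\overline\delta(n)=E\,\Area(W_n).
\]
We write $f\asymp g$ if $cg(n)\le f(n)\le Cg(n)$ for all large $n$ at which both are defined.

\begin{thm}\label{main1}
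Let $d\ge2$ and give $\Z^d$ the presentation \eqref{pres}. There is a constant $\kappa_d$ such that, as $n\to\infty$ through even integers,
\[
E\Big|\frac{\Area(W_n)}{n\log n}-\kappa_d\Big|\to0 .
\]
In particular $\overline\delta(n)\sim\kappa_d\,n\log n$. The constant is given by the Brownian formula \eqref{kappa} and satisfies
\begin{equation}\label{kbounds}
0<(d-1)\kappa_2\le\kappa_d\le\frac{d-1}{8\log2}.
\end{equation}
\end{thm}

\begin{thm}\label{main2}
Let $G$ be a finitely generated nilpotent group which is not virtually cyclic, with any finite presentation. Then $\overline\delta(n)\ge cn\log n$ for all large even $n$. If $\delta(n)\asymp n^\alpha$, then
\begin{align*}
&\overline\delta(n)\asymp n\log n&&\text{for }\alpha=2,\\
&\overline\delta(n)\asymp n^{\alpha/2}&&\text{for }\alpha>2 .
\end{align*}
\end{thm}

The results that we quote are collected in Section 2. In Section 3 we construct $\kappa_d$ and transfer it to random walks. Its positivity is proved in Section 4, and the two theorems are deduced in Section 5.

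\section{Known Results}

\subsection{Strong Approximation}

We use Zaitsev's multidimensional form of the Koml\'os--Major--Tusn\'ady theorem.

\begin{prop}[\cite{Z}]\label{kmt}
Let $S$ be a random walk in $\R^d$ from $0$ with bounded centered steps and nondegenerate covariance. For every $n\ge2$ it can be coupled with a Brownian motion $B$ of the same covariance so that $\Delta=\max_{k\le n}|S(k)-B(k)|$ satisfies $Ee^{c\Delta}\le n^C$. In particular $E\Delta^2\le C(\log n)^2$.
\end{prop}

\subsection{Heat Kernel Estimates}

Let $G=\langle\mathcal X\mid\mathcal R\rangle$ be an infinite nilpotent group and let $|x|$ denote word length. Let $S(n)$ be the product of $n$ independent uniform letters, and $p_n(x)=P(S(n)=x)$. The words of even length represent a subgroup $G_0$ of index at most two. Balls of radius $r$ in $G$ and in $G_0$ have cardinality $\asymp r^\nu$ for some integer $\nu$ \cite{Ba}. The next estimates are those of Hebisch and Saloff-Coste, applied to the two-step walk on $G_0$.

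\begin{prop}[\cite{HS}, Theorem 5.1]\label{hk}
For all $n\ge1$ and $x\in G$, we have $p_n(x)\le Cn^{-\nu/2}e^{-c|x|^2/n}$. For all large even $n$ and all $x\in G_0$ with $|x|\le4\sqrt n$, we have $p_n(x)\ge cn^{-\nu/2}$.
\end{prop}

It follows that $E|S(n)|^\alpha\le C_\alpha n^{\alpha/2}$. Next, let $n,x$ be as in the lower bound, let $t<n$, and condition on $S(n)=x$. Then the law of the first $t$ letters has density at most
\begin{equation}\label{ac}
\frac{\sup_y p_{n-t}(y)}{p_n(x)}\le C\Big(\frac n{n-t}\Big)^{\nu/2}
\end{equation}
with respect to their unconditioned law. The same holds for the last $t$ letters.

We also need two standard estimates in the plane.

\begin{prop}\label{torus}
Let $S$ be simple random walk in $\Z^2$. The following hold for all large odd $R$ and all integers $t\in[R^2/4,R^2]$.

(i) The transition probabilities of $S$ modulo $R$ satisfy $cR^{-2}\le q_t(z,z')\le CR^{-2}$.

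(ii) Let $y,y'\in\Z^2\cap[-R/4,R/4]^2$, and suppose that the coordinate sum of $y'-y$ has the parity of $t$. For either sign, the walk from $y$ has probability at least $cR^{-2}$ to stay in $\R\times(-R/2,R/2)$ up to time $t$ and to end at $y'\pm(2R,0)$.
\end{prop}

Both follow from the local central limit theorem \cite[Chapter 2]{LL} and the Gaussian upper bound. In (i) one sums over the lifts of $z'$, which have both parities since $R$ is odd. In (ii) the method of images shows that $R^2$ times the probability is uniformly close to twice the Dirichlet heat kernel of a strip, which is positive.

\subsection{Corridors}

Let $w$ be a word in $a^{\pm1},b^{\pm1}$. A \emph{chord} is a pair of positions in $w$ which carry mutually inverse letters. According to these letters it is an $a$-chord or a $b$-chord. Chords $\{s<t\}$ and $\{s'<t'\}$ \emph{cross} if $s<s'<t<t'$ or $s'<s<t'<t$. A \emph{pairing} of $w$ is a partition of its positions into chords such that chords of the same type do not cross. A \emph{crossing} of the pairing is a pair of its chords which cross.

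\begin{prop}\label{corridor}
A word $w$ which is trivial in $\langle a,b\mid[a,b]\rangle$ has a pairing with at most $\Area(w)$ crossings.
\end{prop}

This is the usual corridor construction (see \cite{Br}). Take a van Kampen diagram with $\Area(w)$ squares, and join the midpoints of opposite sides in every square. The resulting arcs pair the boundary letters with inverse letters, and arcs of the same type are disjoint. If two chords cross, their arcs meet at the center of a square, and each square serves at most one pair.

The $a$-letters between the ends of an $a$-chord are paired among themselves, so their exponent sum is zero. Hence the two steps joined by an $a$-chord traverse the same vertical line $\{x=i+\frac12\}$. The same holds for $b$-chords and horizontal lines.

\subsection{Spectral Radius}

For a probability measure $\mu$ on a countable group $\Gamma$, let $\|\mu\|\le1$ be the norm of convolution by $\mu$ on $\ell^2(\Gamma)$. This norm is convex and submultiplicative, and $\mu(g)\le\|\mu\|$ for every $g$.

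\begin{prop}[\cite{K}]\label{kesten}
If $g,h\in\Gamma$ freely generate a free subgroup, then the uniform measure on $\{g^{\pm1},h^{\pm1}\}$ has norm $\sqrt3/2$.
\end{prop}

\section{Approximation of areas}

\subsection{Preliminary}

We first extend the area to paths which do not lie in the lattice. A \emph{polygon} is a sequence $x=(x_0,\dots,x_n)$ in $\R^d$, not necessarily closed. Its length is $\ell(x)=\sum_k|x_k-x_{k-1}|$, and we write $x[s,t]=(x_s,x_{s+1},\dots,x_t)$. A \emph{move} inserts a vertex $q$ between two consecutive vertices $p,r$, or is the reverse of such an insertion. Its \emph{cost} is the sum of the areas of the projections of the triangle $pqr$ to the $\binom d2$ coordinate planes. Moves with $p,q,r$ collinear are free. Define
\[
\A(x)=\inf\{\text{total cost of a finite sequence of moves turning $x$ into $(x_0,x_n)$}\}.
\]
Then $\A$ is translation invariant and $\A(\lambda x)=\lambda^2\A(x)$.

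\begin{lem}\label{basic}
(i) $\A(x)\le C\ell(x)^2$.

(ii) If $0=t_0<\dots<t_m=n$, then
\[
|\A(x)-\A(x_{t_0},\dots,x_{t_m})|\le\sum_{j=1}^m\A(x[t_{j-1},t_j]).
\]

(iii) If $y=(y_0,\dots,y_n)$ and $\max_k|x_k-y_k|\le\Delta$, then
\[
|\A(x)-\A(y)|\le C\Delta(\ell(x)+\ell(y)).
\]
In particular $\A$ is continuous.

(iv) If $x_n=x_0$ and $0<t<n$, then $|\A(x)-\A(x[0,t])|\le\A(x[t,n])$.
\end{lem}

\begin{proof}
For (i), delete $x_1,\dots,x_{n-1}$ in this order. For (ii), reduce each piece $x[t_{j-1},t_j]$ to its end points, and note that moves are reversible.

For (iii), pass for free from $x$ to $(x_0,\dots,x_n,y_n,x_n)$. For $k=n-1,\dots,0$, replace $(x_k,x_{k+1},y_{k+1})$ by $(x_k,y_k,y_{k+1})$. This takes two moves, of total cost at most $C\Delta(|x_{k+1}-x_k|+|y_{k+1}-y_k|)$. We arrive at $(x_0,y_0,\dots,y_n,x_n)$. Now reduce $y$ to its end points, and delete $y_0$ and $y_n$ at cost at most $C\Delta(\ell(x)+\ell(y))$. This bounds $\A(x)-\A(y)$, and the other bound is symmetric.

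For (iv), part (ii) gives $\A(x)\le\A(x[0,t])+\A(x[t,n])$, because $\A(x_0,x_t,x_0)=0$. Conversely, we can transform
\[
x[0,t]\to(x_0,\dots,x_t,x_n,x_t)\to(x_0,x_1,\dots,x_n,x_t)\to(x_0,x_n,x_t)\to(x_0,x_t)
\]
at costs arbitrarily close to $0$, $\A(x[t,n])$, $\A(x)$ and $0$.
\end{proof}

For a homomorphism $\phi:G\to\R^d$ and a word $w$, let $\phi[w]$ be the polygon formed by the images of the successive prefixes of $w$.

\begin{lem}\label{compare}
(i) If $w$ is trivial in $G$, then $\A(\phi[w])\le C_\phi\Area(w)$.

(ii) For the presentation \eqref{pres} and the inclusion $\phi:\Z^d\to\R^d$, we have $\A(\phi[w])=\Area(w)$ for every trivial word $w$.
\end{lem}

\begin{proof}
Free reductions of a word and their inverses are realized by free moves. So \eqref{areadef} gives (i) with $C_\phi=\max_{r\in\mathcal R}\A(\phi[r^{\pm1}])$. In the setting of (ii) this maximum is at most $1$.

For the opposite inequality, fix a sequence of moves from $\phi[w]$ to $(0,0)$. Let $u$ be uniform in $(0,1)^d$ and consider the hyperplanes $\{z\in\R^d:z_i=u_i+k\}$, $k\in\Z$. Associate a word with a polygon by writing $a_i^{\pm1}$ each time it traverses a hyperplane of index $i$ in the positive or negative direction. Almost surely this is well defined for all polygons of our sequence. The first word is $w$ and the last is empty. A move multiplies the word, in the free group, by a conjugate of the boundary word of its triangle $T$.

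If $T$ is degenerate, its boundary word is freely trivial. Otherwise the hyperplanes cut $T$ along segments, and almost surely no three segments meet. The element of the free group read along a loop in $T$ is invariant under homotopies which fix the base point and avoid the intersection points of the segments. A small loop around such a point reads a conjugate of some $[a_i,a_j]^{\pm1}$. So the area of the boundary word is at most the number of intersection points. The expected number of points with indices $i,j$ is the area of the projection of $T$ to the $(i,j)$-plane. Summing over the moves and taking expectations, we find that $\Area(w)$ is at most the total cost.
\end{proof}

\subsection{Brownian polygons}

Let $B$ be Brownian motion in $\R^d$ with covariance $I/d$. We write $B[s,t]$ for the polygon of its positions at the integer times from $s$ to $t$. Put
\begin{equation}\label{kappa}
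g(n)=E\,\A(B[0,n]),\qquad\kappa_d=\inf_{m\ge2}\frac{g(m)}{m\log m}\in[0,\infty).
\end{equation}

\begin{prop}\label{bm}
$\A(B[0,n])/(n\log n)\to\kappa_d$ in $L^1$.
\end{prop}

\begin{proof}
Fix $m\ge2$ and let $k=\lfloor\log n/\log m\rfloor$. For $1\le i\le k$ and $0\le j<\lfloor n/m^i\rfloor$, set
\[
Z_{i,j}=\A\big((B(jm^i+lm^{i-1}))_{0\le l\le m}\big).
\]
Reduce these polygons to their end points, first for $i=1$, then for $i=2$, and so on. What remains of $B[0,n]$ has, for each $0\le i\le k$, fewer than $m$ edges of duration $m^i$, and no other edges. Its length $L$ therefore satisfies $EL^2\le C_mn$. By Lemma \ref{basic},
\[
\A(B[0,n])\le\sum_{i,j}Z_{i,j}+CL^2 .
\]
For fixed $i$ the variables $Z_{i,j}$ are independent, and by scaling they have the law of $m^{i-1}\A(B[0,m])$. So $\sum_jZ_{i,j}$ has mean at most $ng(m)/m$ and standard deviation at most $C_m\sqrt{nm^i}$. These standard deviations add up to at most $C_mn$. Hence
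\[
E\Big(\A(B[0,n])-\frac{g(m)}{m\log m}\,n\log n\Big)^+\le C_mn .
\]
Let $Y_n=\A(B[0,n])/(n\log n)$. Since $m$ is arbitrary, $E(Y_n-\kappa_d)^+\to0$. On the other hand $EY_n\ge\kappa_d$ by \eqref{kappa}. The claim follows from
\begin{equation}\label{l1}
E|Y_n-\kappa_d|=2E(Y_n-\kappa_d)^+-E(Y_n-\kappa_d).
\end{equation}
\end{proof}

\subsection{Coupling}

\begin{prop}\label{rw}
Let $S$ be a random walk in $\R^d$ with bounded centered steps of covariance $I/d$. Under the coupling of Proposition \ref{kmt}, for large $n$,
\[
E\,|\A(S[0,n])-\A(B[0,n])|\le Cn\log\log n .
\]
Consequently $\A(S[0,n])/(n\log n)\to\kappa_d$ in $L^1$.
\end{prop}

\begin{proof}
Let $f(t)$ be either $E\A(S[0,t])$ or $g(t)$. Cutting the path in the middle, Lemma \ref{basic} (i) and (ii) give $f(t)\le f(\lfloor t/2\rfloor)+f(\lceil t/2\rceil)+Ct$. Thus
\begin{equation}\label{apriori}
f(t)\le Ct\log(2t).
\end{equation}
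Take the mesoscopic time $s=\lceil(\log n)^2\rceil$. Let $S'$ and $B'$ be the polygons obtained by sampling $S$ and $B$ at the multiples of $s$ below $n$ and at $n$. For the scales below $s$ we do not use the coupling. Lemma \ref{basic} (ii) and \eqref{apriori} give
\[
E|\A(S[0,n])-\A(S')|+E|\A(B[0,n])-\A(B')|\le Cn\log(2s).
\]
For the scales above $s$, note that $\ell(S')$ and $\ell(B')$ have $L^2$ norm at most $Cn/\sqrt s$. By Lemma \ref{basic} (iii), Proposition \ref{kmt} and the Cauchy--Schwarz inequality,
\[
E|\A(S')-\A(B')|\le C(\log n)\,n/\sqrt s\le Cn .
\]
This proves the estimate, and the convergence follows from Proposition \ref{bm}.
\end{proof}

\subsection{Conditioned walks}

\begin{prop}\label{bridge}
Let $G=\langle\mathcal X\mid\mathcal R\rangle$ be nilpotent. Let $\phi:G\to\R^d$ be a homomorphism under which a uniform letter has covariance $I/d$. Then $\A(\phi[W_n])/(n\log n)\to\kappa_d$ in $L^1$.
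\end{prop}

\begin{proof}
Write $x=\phi[W_n]$ and $Y_n=\A(x)/(n\log n)$. Fix $0<\theta<1$ and let $t=\lfloor\theta n\rfloor$. By \eqref{ac}, the first $t$ letters of $W_n$ have density at most $C_\theta$ with respect to independent letters, and so do the last $n-t$. Proposition \ref{rw} therefore gives
\[
\frac{\A(x[0,t])}{n\log n}\to\theta\kappa_d,\qquad\frac{\A(x[t,n])}{n\log n}\to(1-\theta)\kappa_d\qquad\text{in }L^1 .
\]
By Lemma \ref{basic} (iv), $\limsup_nE|Y_n-\kappa_d|\le2(1-\theta)\kappa_d$. Let $\theta\uparrow1$.
\end{proof}

\section{Positivity of the constant}

\subsection{Preliminary}

In this section $d=2$ and the generators are $a,b$. Let $K\ge3$ be an odd integer, to be chosen later, and let $n=K^{2N}$. Let $w$ be the word of the first $n$ steps of an \emph{unconditioned} simple random walk $S$ from the origin, and write $S(n)=(X,Y)$. The word
\[
\widehat w=w\,a^{-X}b^{-Y}
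\]
is trivial in $\Z^2$. Choose, as a function of $w$, a pairing of $\widehat w$ as in Proposition \ref{corridor}. Call a chord \emph{inner} if both of its ends lie in $w$.

An \emph{$l$-interval} is a set of positions of the form $(iK^{2l},(i+1)K^{2l}]\subset(0,n]$. The \emph{level} of a crossing between two inner chords is the least $l$ such that some $l$-interval contains an end of each chord. Let $Q_k$ be the number of such crossings of level $k$ or $k+1$. Then
\begin{equation}\label{sumQ}
\sum_kQ_k\le2\Area(\widehat w).
\end{equation}
We will show that every scale contributes to this sum.

\begin{prop}\label{goal}
There exist $K$, $k_0$ and $c>0$ such that $EQ_k\ge cn$ whenever $k_0\le k\le N-k_0$.
\end{prop}

Fix $1\le k\le N-1$ and set
\[
R=K^k,\qquad m=n/R^2,\qquad M=m/K^2 .
\]
We call the $k$-intervals \emph{blocks} and the $(k+1)$-intervals \emph{superblocks}. There are $m$ blocks and $M$ superblocks.

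Let $U$ be uniform on $\{0,\dots,R-1\}^2$ and independent of $w$, and translate the path of $\widehat w$ so that it starts at $U$. A \emph{wall} is a vertical or horizontal line whose constant coordinate lies in $R\Z+R/2$. Since $R$ is odd, walls contain no lattice points. A letter is \emph{marked} if its step traverses a wall. By the observation after Proposition \ref{corridor}, either both ends of a chord are marked or neither is. Let $v_j$ be the word formed by the marked letters of the $j$-th block, and let $v=v_1\cdots v_m$.

Let $Q_k'$ count those crossings in $Q_k$ whose two chords are marked. An $a$-chord is marked for exactly one value of the first coordinate of $U$, and a $b$-chord for exactly one value of the second. So
\begin{equation}\label{thin}
EQ_k'=R^{-2}EQ_k .
\end{equation}
Let $D$ be the number of letters of $v$ whose chord is not inner. The path $a^{-X}b^{-Y}$ traverses at most $2+(|X|+|Y|)/R$ walls, so
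\begin{equation}\label{ED}
ED\le2+2\sqrt m .
\end{equation}
Finally, call a block \emph{bad} if one of its $(k-1)$-intervals contains both a marked $a$-letter and a marked $b$-letter.

\subsection{Several Lemmas}

The walk may wind many times around a point where two walls meet. To keep the number of possible outcomes bounded, we evaluate words in a group in which the commutator has finite order. Let $\Gamma=SL_2(\Z[\mathrm i])$, and define a homomorphism $\pi$ from the free group to $\Gamma$ by
\[
\pi(a)=\begin{pmatrix}1&1\\0&1\end{pmatrix},\qquad\pi(b)=\begin{pmatrix}1&0\\ \mathrm i&1\end{pmatrix}.
\]
Then $\pi([a,b])$ has trace $1$, and hence order $6$. Nonzero powers of $\pi(a^2)$ map $\{|z_1|<|z_2|\}\subset\mathbb C^2$ into $\{|z_1|>|z_2|\}$, and nonzero powers of $\pi(b^2)$ do the opposite. By the ping-pong lemma, $\pi(a^2)$ and $\pi(b^2)$ freely generate a free group.

The \emph{$a$-subword} of a word $u$ is obtained by erasing its $b$-letters, and the $b$-subword is defined likewise. The \emph{complexity} $\chi(u)$ is the total number of pairs of adjacent equal letters in these two subwords. Thus $\chi(u)=0$ means that the exponents alternate in sign in both subwords.

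\begin{lem}\label{complexity}
(i) There is a finite set $F\subset\Gamma$ such that, for every word $u$, the element $\pi(u)$ is a product of $\chi(u)+1$ elements of $F$.

(ii) Deleting one letter raises $\chi$ by at most one. Deleting two inverse letters which are adjacent in the $a$-subword, or in the $b$-subword, does not raise $\chi$.
\end{lem}

\begin{proof}
A word of complexity zero traces a path on the boundary of one of the four unit squares at the origin. It is freely equal to a power of the boundary word of that square, followed by at most three letters. The boundary word is conjugate to $[a,b]^{\pm1}$, so these words have a finite image $F$ under $\pi$. A general word splits into $\chi(u)+1$ words of complexity zero if we cut it just before the second letter of each pair counted by $\chi$. This proves (i).

Deleting one letter creates at most one new adjacent pair. Replacing $x\,y\,y^{-1}z$ by $xz$ in a subword creates an equal pair only if $x=z$. In that case $x=y$ or $y^{-1}=z$, so an equal pair is also destroyed. This proves (ii).
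\end{proof}

\begin{lem}\label{typical}
(i) There is an absolute constant $C_0$ such that $E\chi(v_j)^2\le C_0$.

(ii) Let $\epsilon>0$. If $K$ is large enough, then for all sufficiently large $k$ each block is bad with probability at most $\epsilon/10$.
\end{lem}

\begin{proof}
Consider a stopping time at which a marked $a$-step has just been made. With conditional probability at least $c$, the walk stays within distance $R/2$ of its current position for the next $R^2$ steps. It then meets no other vertical wall, so the marked $a$-letters alternate until the end of the block. The same applies to $b$. Hence $\chi(v_j)$ has a geometric tail, uniformly in $R$, and (i) follows.

At the start of each block the position is uniform modulo $R$. As $R\to\infty$, the rescaled and linearly interpolated path of the block converges to a planar Brownian motion $(B^1,B^2)$ on $[0,1]$ with uniform starting point in $[0,1]^2$. The path of a bad block belongs to the closed set
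\[
\big\{\exists\,s,t\in[0,1]:\ |s-t|\le K^{-2},\ B^1(s)\in\Z+\tfrac12,\ B^2(t)\in\Z+\tfrac12\big\}.
\]
As $K\to\infty$ these sets decrease to the event that the path hits $(\Z+\frac12)^2$, which has probability zero. The portmanteau theorem gives (ii).
\end{proof}

Put $h_j=\pi(v_j)$. By a \emph{system} we mean a finite family of equations
\[
g_0z_{j_1}g_1z_{j_2}\cdots z_{j_p}g_p=1\qquad(p\ge0,\ g_i\in\Gamma)
\]
in unknowns $z_1,\dots,z_m\in\Gamma$, such that each unknown occurs at most once in the whole family. Its \emph{size} is the number of unknowns which occur.

\begin{lem}\label{system}
There is an absolute constant $\rho\in(0,1)$ such that, for large $R$, any fixed system of size $s$ is solved by $(h_1,\dots,h_m)$ with probability at most $\rho^s$.
\end{lem}

\begin{proof}
The marked word of a time interval is determined by its steps and its starting position modulo $R$. Condition on the positions modulo $R$ at all multiples of $R^2$. Then $h_1,\dots,h_m$ are independent. We claim that their conditional laws $\mu_j$ satisfy $\|\mu_j\|\le\rho$.

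Divide the $j$-th block into three parts of durations $t_1,t_2,t_3\ge R^2/4$, and let $y,y'$ be the positions modulo $R$ at the two division times. By Proposition \ref{torus} (i), each value of $(y,y')$ has conditional probability at least $cR^{-4}$. So with probability at least $c$ the pair has representatives as in Proposition \ref{torus} (ii), with $t=t_2$. Call such a pair good.

Given $(y,y')$ as well, $h_j$ is a product of three independent factors. On the event in Proposition \ref{torus} (ii), the marked word of the middle part has only $a$-letters and has exponent sum $\pm2$. The same argument applies with the coordinates exchanged. Hence, for a good pair, the middle factor takes each of the four values $\pi(a^{\pm2}),\pi(b^{\pm2})$ with conditional probability at least $c'>0$. By Proposition \ref{kesten} its law has norm at most $1-4c'(1-\sqrt3/2)$. Submultiplicativity, followed by averaging over $(y,y')$, proves the claim.

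The left side of an equation with $p$ unknowns now has a conditional law of norm at most $\rho^p$. So the equation holds with conditional probability at most $\rho^p$. Different equations involve disjoint sets of unknowns, and the lemma follows.
\end{proof}

\subsection{Removing the crossings}

The next lemma is deterministic. We keep $C_0$ and $\rho$ from the two preceding lemmas.

\begin{lem}\label{code}
There is an absolute constant $\epsilon>0$ with the following property. If $K^{-2}\le\epsilon$, then there is a non-random collection $\mathcal S$ of at most $\rho^{-m/4}$ systems, each of size at least $m/2$, such that $(h_1,\dots,h_m)$ solves a member of $\mathcal S$ whenever
\begin{equation}\label{hyp}
D+2Q_k'\le\epsilon m,\qquad\#\{\text{bad blocks}\}\le\epsilon m,\qquad\sum_{j}\chi(v_j)^2\le10C_0m .
\end{equation}
\end{lem}

\begin{proof}
Assume \eqref{hyp}. We modify $v$ together with its chords. No letter will ever be moved out of its block.

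\medskip\noindent\emph{Step 1: crossings of levels $k$ and $k+1$.}
Delete the $D$ letters whose chords are not inner. For each crossing counted by $Q_k'$, delete both ends of its $a$-chord. At most $\epsilon m$ letters are deleted, and the remaining chords form a pairing of the remaining word. By Lemma \ref{complexity} (ii), the complexity of a block rises by at most the number of letters deleted from it.

\medskip\noindent\emph{Step 2: crossings of lower level.}
Let $I$ be an interval of positions, and consider the chords with exactly one end in $I$. We define their \emph{standard order} as follows. First come the chords whose other end is to the left of $I$, and then those whose other end is to the right. Within each group they are listed by decreasing position of the other end. Two such chords do not cross if and only if their ends in $I$ appear in the standard order.

We treat the bad blocks one after another. In a bad block, first delete all chords with both ends in it. An innermost such $a$-chord joins adjacent letters of the $a$-subword, and similarly for $b$. Deleting from the inside out, we see from Lemma \ref{complexity} (ii) that the complexity does not rise. Then rearrange the remaining letters of the block, carrying their chords along, into the standard order.

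Chords of the same type were already in that order. So the rearrangement changes neither the $a$-subword nor the $b$-subword, and it preserves the complexity. Afterwards no two chords with an end in this block cross. For all other pairs of surviving chords, nothing changes as to whether they cross. In particular no crossing is created.

Let $v'$ be the resulting word. Its pairing has the property that
\begin{equation}\label{far}
\text{two chords with ends in a common superblock do not cross.}
\end{equation}
Indeed, such a crossing would have been present at the start, with level at most $k+1$. Levels $k$ and $k+1$ were removed in Step 1. If the level was at most $k-1$, then both chords had an end in the same bad block, and the crossing was removed in Step 2.

\medskip\noindent\emph{Step 3: cutting into mutually inverse pieces.}
Let $H$ be the graph on the $M$ superblocks in which $J\ne J'$ are adjacent if a chord of $v'$ joins them. Place the superblocks in order at the vertices of a convex polygon. The edges arising from $a$-chords do not cross, so they are contained in a triangulation. There are at most $4^M$ triangulations, each with at most $2M$ edges. The same holds for $b$. Hence $H$ has at most $4M$ edges, and there are at most $256^M$ possibilities for $H$.

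Call a letter of $v'$ \emph{external} if its partner lies in another superblock. By \eqref{far}, a chord with both ends in a superblock $J$ crosses no chord at all. So each maximal stretch of non-external letters in $J$ is paired within itself without crossings, and is freely trivial. Also by \eqref{far}, the external letters of $J$ appear in the standard order. Those with partners in a given $J'$ are therefore consecutive among them.

It follows that a superblock $J$ which is not isolated in $H$ can be cut into subwords $v'(J,J')$, one for each neighbor $J'$, so that $v'(J,J')$ contains exactly the external letters of $J$ with partners in $J'$. The order of these subwords in $J$ is determined by $H$. The chords between $J$ and $J'$ do not cross, so in the free group
\begin{equation}\label{eqs}
v'(J,J')\,v'(J',J)=1\ \text{ for each edge $JJ'$},\qquad v'(J)=1\ \text{ for each isolated $J$}.
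\end{equation}
Here $v'(J)$ is the part of $v'$ in $J$. We have made at most $8M$ cuts. Assign each cut to a block of its superblock which contains it, possibly at an end.

\medskip\noindent\emph{Step 4: counting.}
Call a block \emph{exceptional} if it lost a letter in Step 1, is bad, or has a cut assigned to it. Since $M\le\epsilon m$, at most $10\epsilon m$ blocks are exceptional. The cuts divide their words into at most $18\epsilon m$ \emph{fragments}, some of which may be empty. By \eqref{hyp} and the Cauchy--Schwarz inequality, the original complexities of the exceptional blocks add up to at most $10\sqrt{C_0\epsilon}\,m$. Step 1 adds at most $\epsilon m$ to this sum, while Step 2 and cutting add nothing. Thus
\begin{equation}\label{weight}
\sum_{\text{fragments }u}(\chi(u)+1)\le\eta m,\qquad\eta:=19\epsilon+10\sqrt{C_0\epsilon}.
\end{equation}

Every other block still carries its original word $v_j$, and this word occurs in one piece in exactly one of the equations \eqref{eqs}. Apply $\pi$ to \eqref{eqs}, and regard the images of the fragments as coefficients. We obtain a system of size at least $(1-10\epsilon)m$ which is solved by $(h_1,\dots,h_m)$. Let $\mathcal S$ consist of all systems which arise in this way from some outcome satisfying \eqref{hyp}.

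Such a system is determined by $H$, the set of exceptional blocks, and the following string. For each fragment $u$ in turn, write $\chi(u)+1$ elements of $F$ with product $\pi(u)$. Follow them by one of two symbols, which says whether $u$ ends at a cut or is the last fragment of its block. By \eqref{weight} the string has length at most $2\eta m$. Therefore
\[
\#\mathcal S\le256^{\epsilon m}\,(\#F+3)^{2\eta m}\sum_{i\le10\epsilon m}\binom mi .
\]
The right side is at most $e^{\beta(\epsilon)m}$, where $\beta(\epsilon)\to0$ as $\epsilon\to0$. Choose $\epsilon\le1/20$ so small that $e^{\beta(\epsilon)}\le\rho^{-1/4}$.
\end{proof}

\subsection{Conclusion}

\begin{proof}[Proof of Proposition \ref{goal}]
Take $\epsilon$ from Lemma \ref{code}. Then fix an odd $K$ with $K^{-2}\le\epsilon$ for which Lemma \ref{typical} (ii) applies. If $k_0$ is large and $k_0\le k\le N-k_0$, then both $R$ and $m$ are large. In that case each of the following events has probability at least $9/10$:
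\begin{itemize}
\item $\sum_j\chi(v_j)^2\le10C_0m$, by Lemma \ref{typical} (i);
\item at most $\epsilon m$ blocks are bad, by Lemma \ref{typical} (ii);
\item $D\le\epsilon m/2$, by \eqref{ED};
\item $(h_1,\dots,h_m)$ solves no member of $\mathcal S$, since by Lemma \ref{system} the complement has probability at most $\rho^{-m/4}\rho^{m/2}$.
\end{itemize}
On their intersection, Lemma \ref{code} forces $Q_k'>\epsilon m/4$. Hence by \eqref{thin},
\[
EQ_k=R^2EQ_k'\ge R^2\cdot\frac6{10}\cdot\frac{\epsilon m}4=\frac{3\epsilon}{20}\,n .\qedhere
\]
\end{proof}

\begin{prop}\label{positive}
$\kappa_2>0$.
\end{prop}

\begin{proof}
By \eqref{sumQ} and Proposition \ref{goal}, $E\Area(\widehat w)\ge cn\log n$ for $n=K^{2N}$ with $N$ large. By Lemma \ref{compare} (ii) and Lemma \ref{basic},
\[
\Area(\widehat w)\le\A(S[0,n])+C|S(n)|^2 .
\]
By Proposition \ref{rw}, the right side has mean $(\kappa_2+o(1))n\log n$.
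\end{proof}

\section{Proof of Main Theorems}

\subsection{Free abelian groups}

\begin{proof}[Proof of Theorem \ref{main1}]
The convergence follows from Lemma \ref{compare} (ii) and Proposition \ref{bridge}, applied to the inclusion $\Z^d\to\R^d$. It remains to check \eqref{kbounds}.

The cost of a move is the sum of the costs of its projections to the coordinate planes. So $\A(x)$ is at least the sum of the values of $\A$ on the $\binom d2$ projections of $x$. Each projection of $B$ is $\sqrt{2/d}$ times a planar Brownian motion of covariance $I/2$. Hence
\[
\kappa_d\ge\binom d2\frac2d\,\kappa_2=(d-1)\kappa_2 ,
\]
which is positive by Proposition \ref{positive}. For the upper bound, two independent standard Gaussian vectors in the plane span a triangle of mean area $1/2$. Thus $g(2)\le\binom d2/(2d)=(d-1)/4$, and we take $m=2$ in \eqref{kappa}.
\end{proof}

\subsection{Nilpotent groups}

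Let $G$ be as in Theorem \ref{main2}. Fix a shortest word $\gamma_x$ for each $x\in G$. For any word $u$, let $\bar u$ be the element that it represents, and put $\Area^*(u)=\Area(u\gamma_{\bar u}^{-1})$. We need \eqref{young} for bridges whose end points may differ. The proof is the dyadic argument of Young \cite{Y}.

\begin{lem}\label{upper}
Suppose that $\delta(n)\le Cn^\alpha$. Let $\psi(n)=n\log(2n)$ if $\alpha=2$, and $\psi(n)=n^{\alpha/2}$ if $\alpha>2$. Let $w$ be a uniform word of large even length $n$. Then for all $x\in G_0$ with $|x|\le4\sqrt n$,
\[
E(\Area^*(w)\mid\bar w=x)\le C\psi(n).
\]
\end{lem}

\begin{proof}
Filling a geodesic triangle gives, for all words $u,u'$,
\begin{equation}\label{tri}
\Area^*(uu')\le\Area^*(u)+\Area^*(u')+C(|\bar u|^\alpha+|\bar u'|^\alpha).
\end{equation}
So the unconditioned mean $f(t)$ of $\Area^*$ at length $t$ satisfies
\[
f(t)\le f(\lfloor t/2\rfloor)+f(\lceil t/2\rceil)+Ct^{\alpha/2},
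\]
and hence $f(t)\le C\psi(t)$. Apply \eqref{tri} to the two halves of the conditioned word. By \eqref{ac}, each term on the right has conditional mean at most $C$ times its unconditioned mean.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main2}]
A finitely generated nilpotent group whose abelianization has rank at most one is virtually cyclic. So there is a homomorphism $\phi:G\to\R^2$ whose image spans the plane. After a linear change of coordinates, a uniform letter has covariance $I/2$. By Lemma \ref{compare} (i) and Propositions \ref{bridge} and \ref{positive},
\[
\overline\delta(n)\ge C_\phi^{-1}E\,\A(\phi[W_n])\ge cn\log n
\]
for large even $n$. The upper bounds are the case $x=1$ of Lemma \ref{upper}. Only the lower bound for $\alpha>2$ is left. For this we make the walk follow a loop of maximal area.

Fix an integer $k\ge2$, let $n$ be large and even, and put $r=\lfloor\sqrt{n/k}\rfloor$. Choose even times $0=t_0<\dots<t_k=n$ with $|t_j-t_{j-1}-n/k|\le2$. Write $W_n=w_1\cdots w_k$ accordingly, and let $y_j$ be the element represented by $w_1\cdots w_j$. Choose a trivial word $u=u_1\cdots u_k$ of area $\delta(kr)$, with each $u_j$ of length at most $r$. Let $x_j$ be the element represented by $u_1\cdots u_j$, and consider the event
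\[
V=\{|x_j^{-1}y_j|\le r\text{ for all }0<j<k\}.
\]
Each of these $k-1$ balls contains at least $cr^\nu$ elements of $G_0$, and $|y_{j-1}^{-1}y_j|\le3r$ on $V$. So Proposition \ref{hk} gives
\[
P(V)\ge\frac{(cr^\nu)^{k-1}(cr^{-\nu})^k}{p_n(1)}\ge c_k>0 .
\]

Let $e_j$ be a shortest word for $x_j^{-1}y_j$, so that $e_0$ and $e_k$ are empty. On $V$, the word $u_j$ can be converted to $e_{j-1}\gamma_{\bar w_j}e_j^{-1}$ using at most $\delta(6r)$ relations. It can then be converted to $e_{j-1}w_je_j^{-1}$ using $\Area^*(w_j)$ more. Hence on $V$,
\[
\delta(kr)\le\Area(W_n)+k\,\delta(6r)+\sum_{j=1}^k\Area^*(w_j).
\]
Given $y_0,\dots,y_k$ satisfying $V$, each $w_j$ is a bridge covered by Lemma \ref{upper}. Therefore, for large $n$,
\[
E(\Area(W_n)\mid V)\ge c(kr)^\alpha-Ckr^\alpha ,
\]
where $c$ and $C$ do not depend on $k$. Fix $k$ so large that the right side is at least $r^\alpha$. Then $\overline\delta(n)\ge c_kr^\alpha\ge cn^{\alpha/2}$.
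\end{proof}

\begin{rem}
We have not found the value of $\kappa_d$, even for $d=2$. The existence of a limiting constant is proved only for the presentation \eqref{pres}. For other presentations of $\Z^d$, and for the other nilpotent groups with quadratic Dehn function, Theorem \ref{main2} gives the order $n\log n$ up to constants.
\end{rem}

\end{document}
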